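\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\X}{\mathscr{X}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mle}{\hat\theta_T}

\begin{document}

\title{Hawkes process under loss of information and efficiency of the maximum likelihood estimator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that local asymptotic normality of a mixing process survives any non-degenerate loss of information, with no assumption on the speed at which the filter forgets. As the main application, we show that the exact maximum likelihood estimator of a multivariate Hawkes process is asymptotically normal and efficient when the events are binned, thinned, unlabelled or partly hidden, provided the parameter remains identifiable globally and to first order. The same theorem applies to geometrically ergodic hidden Markov models on general state spaces.
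\end{abstract}

\section{Introduction}

The Hawkes process \cite{Hawkes} is the standard model for events that trigger further events. It is fitted to earthquakes, infections, neuronal spikes and financial orders.

When every event time is recorded, its maximum likelihood estimator (MLE) $\mle$ is well understood. Asymptotic normality goes back to \cite{Ogata}. For exponential kernels, \cite{CY} proved convergence of moments, that is,
\begin{equation}\label{intro}
E\Big[f\big(\sqrt T(\mle-\theta_0)\big)\Big]=\int f(z)\,\phi(z;\Gamma^{-1})\,dz+o(1)
\end{equation}
for continuous $f$ of polynomial growth. Here $\Gamma$ is the Fisher information per unit time and $\phi(\cdot\,;\Sigma)$ is the density of $N(0,\Sigma)$. Goda \cite{Goda} added the term of order $T^{-1/2}$ for smooth $f$. All these proofs use that the derivatives of the log-likelihood are explicit additive functionals of an ergodic process.

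Real records are often coarser. Infections are counted by the day, small earthquakes are missed, and most neurons of a network are not observed. The likelihood is then an integral over all histories compatible with the record, and the additive structure is lost. It can be handled numerically \cite{SCAP,CKS}. The limit theorems we know, however, concern substitutes for the MLE, such as the Whittle estimator for counts \cite{CL}. To our knowledge even the leading term (\ref{intro}) has not been established for the MLE from binned counts, for any kernel.

The same obstacle is familiar for hidden Markov models. There, normality of the MLE is proved by showing that the filter forgets its initial condition geometrically fast. This is usually ensured by a uniform lower bound on the transition density, which essentially confines the state space to be compact \cite{BRR,JP,DMR}. For consistency this restriction was removed in \cite{DMOH}. We know of no normality theorem of comparable generality.

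In this paper we prove (\ref{intro}) for a general mixing process observed through an arbitrary non-degenerate map, together with efficiency, Wilks' theorem and the Bernstein--von Mises theorem. For Hawkes processes the non-degeneracy is automatic, so the recording mechanism may be any function of the events in each period. The proof runs as follows.

First, the observed likelihood ratio is the conditional expectation of the complete one. This is the viewpoint of Le Cam and Yang \cite{LY}, who proved that local asymptotic normality (LAN) is preserved under loss of information for independent observations.

Second, given the record, distant parts of the hidden process are almost independent. This phenomenon was discovered by van Handel \cite{vH} and Tong and van Handel \cite{TvH}, and our non-degeneracy condition is modelled on theirs. We give a short proof of the version we need, using relative weak mixing in the sense of Furstenberg \cite{Fur}. The statement comes with no rate.

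Third, and this is the main new point, no rate is needed. We cut the observation period into a \emph{fixed} number $k$ of blocks, let $T\to\infty$, and only then let $k\to\infty$. The complete-data score controls all remainders, and we never differentiate a filter. A superadditivity argument then shows that the information converges, and the method of Ibragimov and Has'minskii \cite{IH} leads from LAN to the estimators.

Our results are of first order. We do not obtain an Edgeworth correction for incomplete data, and we do not treat kernels with infinite mean.

Section 2 gives the general theory. Section 3 collects the required properties of the Hawkes process, and Section 4 states the main theorem for it. Section 5 treats hidden Markov models and shows that non-degeneracy cannot be dropped. All proofs are in the Appendix.

\section{Likelihood analysis under loss of information}

\subsection{Local asymptotic normality under a mixing condition}

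Let $\mathsf S$ be a standard Borel space and $\Omega=\mathsf S^{\Z}$, with coordinates $X_k$ and shift $\tau$, so that $X_k\circ\tau=X_{k+1}$. The variable $X_k$ describes all that happens in period $k$. We record only
\[
Y_k=\Phi(X_k),
\]
where $\Phi$ is a measurable map into a standard Borel space. For $I\subset\Z$, let $\X_I$ and $\Y_I$ be the $\sigma$-fields generated by $X_I=(X_k)_{k\in I}$ and $Y_I$. Put $Y=Y_{\Z}$ and $\Y=\Y_{\Z}$. We write $a\in\X_I$ when $a$ is $\X_I$-measurable. Let $P$ be a stationary law on $\Omega$, with expectation $E$.

\begin{description}
\item[{[A1]}] (Mixing property) For some $\kappa>0$,
\[
\alpha(r)=\sup\big\{|E[ab]-E[a]E[b]| : a\in\X_{\le0},\ b\in\X_{>r},\ |a|,|b|\le1\big\}=O(r^{-\kappa}).
\]
\item[{[A2]}] (Non-degeneracy) There are $q_0\ge1$ and events $A\in\X_{\le0}$, $B\in\X_{>0}$ of positive probability with the following property. For every $q\ge q_0$, the law of $(X_{\le0},Y_{(0,q]},X_{>q})$ has a density with respect to the product of its three marginals, and this density is positive almost everywhere on $A\cap\tau^{-q}B$.
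\end{description}

Condition [A2] says that a finite stretch of the record cannot forbid a past in $A$ from being followed by a future in $B$. It involves no bound on the density.

\begin{proposition}\label{local}
Assume \textnormal{[A1]} and \textnormal{[A2]}. There is a sequence $\varepsilon(r)\to0$ such that, for all $T\ge1$ and all $a\in\X_{\le0}$, $b\in\X_{>r}$, $F\in\X_{(0,T]}$ bounded by one,
\begin{align}
E\big|E[ab\,|\,\Y]-E[a\,|\,\Y]\,E[b\,|\,\Y]\big|&\le\varepsilon(r),\label{cmix}\\
E\big|E[F\,|\,\Y]-E[F\,|\,\Y_{(-r,T+r]}]\big|&\le\varepsilon(r).\label{cloc}
\end{align}
\end{proposition}

We now introduce the model. Let $\Theta\subset\R^d$ be compact and convex, with the true value $\theta_0$ in its interior. Let $P_\theta$, $\theta\in\Theta$, be laws of $(X_k)_{k\ge1}$ that are mutually equivalent on each $\X_{(0,T]}$. They need not be stationary. We assume throughout that $P_0=P_{\theta_0}$ is equivalent to $P$ on $\X_{>0}$. Denote the density by $D$, and extend $P_0$ to $\Omega$ as $D\cdot P$. Convergence in probability then has the same meaning under $P$ and $P_0$.

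For $u\in\mathbb U_T=\sqrt T(\Theta-\theta_0)$, the complete and the observed likelihood ratios are
\[
Z^X_T(u)=\frac{dP_{\theta_0+u/\sqrt T}}{dP_0}\bigg|_{\X_{(0,T]}},\qquad
Z_T(u)=E_0\big[Z_T^X(u)\,\big|\,\Y_{(0,T]}\big].
\]

\begin{description}
\item[{[A3]}] (LAN of the complete data) There is an $\R^d$-valued sequence $\xi_k=\xi_0\circ\tau^k\in\X_{\le k}$, with all moments finite and $E[\xi_k\,|\,\X_{<k}]=0$, such that for every $u$
\[
\log Z^X_T(u)=\frac{u'}{\sqrt T}\sum_{k=1}^T\xi_k-\frac12u'Ju+o_P(1),\qquad J=E[\xi_0\xi_0'].
\]
\end{description}

Put $s_T=T^{-1/2}E[\xi_1+\dots+\xi_T\,|\,\Y_{(0,T]}]$ and $\Gamma_T=E[s_Ts_T']$.

\begin{theorem}\label{lan}
Assume \textnormal{[A1]--[A3]}. Then $\Gamma_T$ converges to a matrix $\Gamma$ with $0\le\Gamma\le J$, and $s_T\Rightarrow N(0,\Gamma)$ under both $P_0$ and $P$. For every $u\in\R^d$,
\[
\log Z_T(u)=u's_T-\tfrac12u'\Gamma u+o_P(1).
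\]
\end{theorem}

\subsection{Maximum likelihood estimator}

We need two more conditions. The first concerns only the complete data. The second asks for some $\sqrt T$-consistent statistic, however inefficient.

\begin{description}
\item[{[B1]}] For some $m>\max(d,2)$ and $C>0$, and for all $T$ and $u,v\in\mathbb U_T$,
\[
E_0\big|Z^X_T(u)^{1/m}-Z^X_T(v)^{1/m}\big|^m\le C|u-v|^m .
\]
\item[{[B2]}] There are $\Y_{(0,T]}$-measurable random vectors $M_T$, a map $M$ on $\Theta$ and $c>0$ such that $|M(\theta)-M(\theta_0)|\ge c|\theta-\theta_0|$ on $\Theta$ and
\[
\limsup_{T\to\infty}\,\sup_{\theta\in\Theta}E_\theta\big|\sqrt T\,(M_T-M(\theta))\big|^p<\infty\quad\text{for all }p\ge1 .
\]
\end{description}

Under [B1] the field $Z_T$ has a continuous version, as shown in the Appendix, and we use this version. The MLE $\mle$ is any measurable maximiser over $\Theta$ of the likelihood of $Y_1,\dots,Y_T$. Put $\hat u_T=\sqrt T(\mle-\theta_0)$.

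\begin{theorem}\label{mle}
Assume \textnormal{[A1]--[A3]}, \textnormal{[B1]} and \textnormal{[B2]}. Then $\Gamma$ is positive definite, and the following hold.
\begin{enumerate}
\item[(i)] $\hat u_T=\Gamma^{-1}s_T+o_P(1)\Rightarrow N(0,\Gamma^{-1})$. Under $P_0$, (\ref{intro}) holds for every continuous $f$ of polynomial growth.
\item[(ii)] $2\log Z_T(\hat u_T)\Rightarrow\chi^2_d$.
\item[(iii)] Take a prior with a continuous positive density on $\Theta$, and let $\varpi_T$ be the posterior density of $\sqrt T(\theta-\theta_0)$. For every $p\ge0$,
\[
\int(1+|u|^p)\,\big|\varpi_T(u)-\phi(u-\hat u_T;\Gamma^{-1})\big|\,du=o_P(1).
\]
\end{enumerate}
\end{theorem}

By LAN and (i), $\mle$ is regular and attains the bound in H\'ajek's convolution theorem \cite[Chapter II]{IH}. Thus it is efficient among regular estimators based on the record. By (iii), the posterior mean is efficient too, and $T$ times the posterior covariance estimates $\Gamma^{-1}$ consistently. The weak limits also hold under $P$, that is, when stationary data are analysed with the likelihood of a fixed initial condition.

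Condition [B2] reduces to identifiability. Suppose that each $\theta$ comes with a stationary law $\bar P_\theta$. For a vector-valued statistic $g=g(Y_1,\dots,Y_L)$, put $m_g(\theta)=\bar E_\theta[g]$. We call $g$ \emph{admissible} if
\begin{equation}\label{adm}
\sup_{\theta\in\Theta,\ T\ge L}\ T^{-1/2}\Big\|\sum_{k=0}^{T-L}\big(g\circ\tau^k-m_g(\theta)\big)\Big\|_{L^p(P_\theta)}<\infty\quad\text{for all }p\ge1 .
\end{equation}

\begin{description}
\item[{[C1]}] If $\theta\ne\theta_0$, then $Y$ has different laws under $\bar P_\theta$ and $\bar P_{\theta_0}$.
\item[{[C2]}] Some admissible $g$ satisfies $\liminf_{\theta\to\theta_0}|m_g(\theta)-m_g(\theta_0)|/|\theta-\theta_0|>0$.
\end{description}

\begin{lemma}\label{ident}
If every bounded $g$ is admissible, then \textnormal{[B1]}, \textnormal{[C1]} and \textnormal{[C2]} imply \textnormal{[B2]}.
\end{lemma}

\section{Hawkes process with a general kernel}

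\subsection{Definition}

Let $N=(N^i)_i$ be a point process with finitely many types. Under $P_\theta$ it starts empty at time $0$, and $N^i$ has the intensity
\[
\lambda^i_t(\theta)=\mu^i(\theta)+\sum_j\int_{(0,t)}h^{ij}(t-s;\theta)\,dN^j_s .
\]

\begin{description}
\item[{[H]}] The functions $\mu^i>0$ and $h^{ij}\ge0$ are of class $C^2$ in $\theta$. The $h^{ij}$ and their first two $\theta$-derivatives are bounded in absolute value by a bounded nonincreasing function $e(t)$ with $\int_0^\infty t^{1+\kappa}e(t)\,dt<\infty$ for some $\kappa>0$. For every $\theta\in\Theta$, the matrix $(\int_0^\infty h^{ij}(t;\theta)\,dt)_{ij}$ has spectral radius less than one.
\end{description}

Let $\bar P_\theta$ be the law of the stationary version \cite{HO}, and put $P=\bar P_{\theta_0}$. We take the recording period as the unit of time. Let $X_k$ be the configuration of $N$ on $(k-1,k]$, translated to $(0,1]$. The map $\Phi$ is arbitrary. We write $N(I)$ for the number of events of all types in $I$.

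\subsection{Mixing property and non-degeneracy}

\begin{proposition}\label{hmix}
Assume \textnormal{[H]}. Then $P_0$ and $P$ are equivalent on $\X_{>0}$, and \textnormal{[A1]} holds. For every $\Phi$, \textnormal{[A2]} holds with $A=B=\Omega$.
\end{proposition}

\subsection{Complete likelihood and local statistics}

The log-likelihood of the complete data is
\[
l_T(\theta)=\sum_i\Big(\int_{(0,T]}\log\lambda^i_t(\theta)\,dN^i_t-\int_0^T\lambda^i_t(\theta)\,dt\Big).
\]

\begin{proposition}\label{hlik}
Assume \textnormal{[H]}. Then \textnormal{[A3]} and \textnormal{[B1]} hold. Every statistic $g=g(Y_1,\dots,Y_L)$ bounded by a polynomial in $N((0,L])$ is admissible.
\end{proposition}

\section{Maximum likelihood estimator for the incompletely observed Hawkes process}

Theorems \ref{lan} and \ref{mle}, Lemma \ref{ident} and Propositions \ref{hmix} and \ref{hlik} together give our main theorem.

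\begin{theorem}\label{main}
Assume \textnormal{[H]}, and let the record $Y_k=\Phi(X_k)$ be any measurable function of the events in $(k-1,k]$. Then the exact likelihood of $Y_1,\dots,Y_T$ is locally asymptotically normal at $\theta_0$, with information $\Gamma=\lim\Gamma_T$.

If moreover \textnormal{[C1]} and \textnormal{[C2]} hold, then $\Gamma$ is positive definite and all conclusions of Theorem \ref{mle} hold. In particular the MLE is efficient, and
\[
E_0\Big[f\big(\sqrt T(\mle-\theta_0)\big)\Big]\to\int f(z)\,\phi(z;\Gamma^{-1})\,dz
\]
for every continuous $f$ of polynomial growth.
\end{theorem}

The theorem covers the following records and all their combinations.
\begin{itemize}
\item Counts per period, censored counts, or rounded event times.
\item Hidden components, or events whose types have been erased.
\item Random non-detection: split each type into a detected and a missed type, and hide the latter.
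\item Poisson background noise: add a type with zero kernels, and erase its label.
\end{itemize}
For the model of \cite{Goda}, no identifiability assumption is left to check.

\begin{corollary}\label{expo}
Let $N$ be univariate with baseline $\mu$ and kernel $\alpha e^{-\beta t}$, and let $\Theta$ be a compact convex subset of $\{(\mu,\alpha,\beta):\mu>0,\ 0<\alpha<\beta\}$. Suppose that each event is detected independently with a known probability $p\in(0,1]$, and that only the numbers of detected events in bins of a fixed width are recorded. Then all conclusions of Theorem \ref{mle} hold, whatever the bin width.
\end{corollary}

\section{Further examples}

\subsection{Hidden Markov models}

Let $(U_k)$ be a Markov chain on a standard Borel space, with kernel $Q_\theta$ and transition density $q_\theta(x,x')$. Given the chain, the $Y_k$ are independent with densities $g_\theta(U_k,y)>0$. All densities refer to fixed $\sigma$-finite measures. Under $P_\theta$, $U_1$ has a fixed law $\nu$. We assume the following for some finite function $V\ge1$, where $\|\cdot\|_V$ is the $V$-variation norm.

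\begin{description}
\item[{[M1]}] There are invariant laws $\pi_\theta$ with $\sup_\theta\pi_\theta(V)<\infty$ and constants $C>0$, $c<1$ such that $\|Q^k_\theta(x,\cdot)-\pi_\theta\|_V\le Cc^kV(x)$ for all $\theta,k,x$. The law $\nu$ is equivalent to $\pi_{\theta_0}$, and $\nu(V)<\infty$.
\item[{[M2]}] The set $\{q_\theta>0\}$ does not depend on $\theta$. The functions $\log q_\theta$ (on this set) and $\log g_\theta$ are $C^2$ in $\theta$. Their first two derivatives are bounded by $H_1(x,x')$ and $H_2(x,y)$ respectively, where for all $p\ge1$ and $\theta\in\Theta$
\[
\int H_1^p\,q_\theta\,dx'+\int H_2^p\,g_\theta\,dy\le C_pV(x).
\]
\end{description}

\begin{theorem}\label{hmm}
Under \textnormal{[M1]} and \textnormal{[M2]}, the conclusions of Theorem \ref{lan} hold. Every statistic $g$ with $\sup_{\theta,k}\|g\circ\tau^k\|_{L^p(P_\theta)}<\infty$ for all $p$ is admissible. If also \textnormal{[C1]} and \textnormal{[C2]} hold, then so do the conclusions of Theorem \ref{mle}.
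\end{theorem}

The state space need not be compact, and the transition density may vanish.

\begin{example}
Consider the stochastic volatility model $U_k=\rho U_{k-1}+\sigma\epsilon_k$, $Y_k=be^{U_k/2}\eta_k$, with independent standard normal noises and $\nu=N(0,1)$. Let $\Theta$ be a compact convex subset of $\{|\rho|<1,\ \sigma>0,\ b>0\}$. Conditions [M1] and [M2] hold with $V(x)=e^{|x|}$, $H_1=C(1+x^2+x'^2)$ and $H_2=C(1+y^2e^{-x})$. The parameter is a smooth function of the mean, the variance and the first autocovariance of $\log Y_k^2$, which gives [C1] and [C2]. Hence the exact MLE is asymptotically normal and efficient.
\end{example}

\subsection{Failure without non-degeneracy}

The next example uses the classical mechanism of filter instability, cf.\ \cite{vH}.

\begin{example}
Let $\Theta=[-\frac12,\frac12]$ and $\theta_0=0$. Let $\epsilon_k=\pm1$ be i.i.d.\ with mean $\theta$, and let $V_k$ be i.i.d.\ $N(\theta,1)$ and independent of them. Put
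\[
X_k=(\epsilon_{k-1},\epsilon_k,V_k),\qquad Y_k=(\epsilon_{k-1}\epsilon_k,V_k).
\]
Conditions [A1], [A3] and [B1] hold, and [B2] holds with the sample mean of the $V_k$. The record determines $(\epsilon_0,\dots,\epsilon_T)$ up to one global sign. Averaging $Z^X_T$ over this sign gives
\[
\log Z_T(u)\Rightarrow\log\cosh(uG_1)+uG_2-u^2,
\]
jointly in finitely many $u$, where $G_1,G_2$ are independent standard normal variables. The limit is not quadratic in $u$, so LAN fails. Thus [A2] cannot be omitted, even for an identifiable model with four hidden states.
\end{example}

\section{Appendix}

We write $x\lesssim y$ if $x\le Cy$ for a constant $C$ that does not depend on $T$, on $\theta$, or on the number $k$ of blocks used below. Unless another law is indicated, norms refer to $P$. By [A1], $P$ is ergodic.

\subsection{Proofs of Subsection 2.1}

\begin{proof}[Proof of Proposition \ref{local}]
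\emph{Step 1: joining a past to a future.}
Fix $q\ge q_0$ and write $(X^-,Y^0,X^+)=(X_{\le0},Y_{(0,q]},X_{>q})$. Let $Q$ be the product of the three marginal laws, and let $\rho$ be the density in [A2]. The whole record $Y$ is a function of this triple.

Under $Q$, the conditional law of $(X^-,X^+)$ given $Y$ is a product $Q^Y_-\otimes Q^Y_+$. By Bayes' formula, the corresponding conditional law $P^Y_\pm$ under $P$ is proportional to $\rho\cdot(Q^Y_-\otimes Q^Y_+)$. Its marginals therefore satisfy $P^Y_-\ll Q^Y_-$ and $P^Y_+\ll Q^Y_+$. Since $\rho>0$ almost everywhere on $A\times B$, we obtain, $P$-almost surely,
\begin{equation}\label{glue}
1_{A\times B}\cdot\big(P^Y_-\otimes P^Y_+\big)\ll P^Y_\pm .
\end{equation}

\emph{Step 2: relative weak mixing.}
Let $X,X',X''$ be conditionally independent given $Y$, each with the conditional law of $X$ given $Y$. They form a stationary process. Let $f$ be bounded with $E[f\,|\,\Y]=0$. We claim that
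\begin{equation}\label{rwm}
\frac1K\sum_{j=1}^Kf(\tau^jX)f(\tau^jX')\to0\quad\text{in }L^2 .
\end{equation}
By the ergodic theorem, the left side converges in $L^2$ to a shift-invariant function $\psi(X,X')$. Approximate $\psi$ by functions of finitely many coordinates, and shift these far to the left or far to the right. This shows that for all $j\in\Z$ and $q\ge q_0$ there are $\psi_-$ and $\psi_+$ with
\[
\psi(X,X')=\psi_-(X,X'_{\le j})=\psi_+(X,X'_{>j+q})\quad\text{a.s.}
\]
Condition on $X$, which determines $Y$, and apply (\ref{glue}) shifted by $j$. The second equality remains true when $X'_{>j+q}$ is replaced by $X''_{>j+q}$, on the event $\{\tau^jX'\in A,\ \tau^{j+q}X''\in B\}$. On this event, therefore, $\psi(X,X')=\psi(X,X'')$ almost surely.

Each of $X'$ and $X''$ is ergodic, so almost surely the event occurs for some $j$ and some $q\ge q_0$. Hence $\psi(X,X')=\psi(X,X'')$ almost surely. Given $X$, these two variables are independent with the same law, so $\psi=E[\psi\,|\,X]$. This conditional expectation is zero, because $E[f(\tau^jX')\,|\,X]=0$ for all $j$. This proves (\ref{rwm}).

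\emph{Step 3: a given variable is uncorrelated with most translates.}
Let $W\in L^1(P)$, $W_j=W\circ\tau^j$ and $w_j=E[W_j\,|\,\Y]$. We show that
\begin{equation}\label{eta}
\eta_K=\sup_{|F|\le1}\ \frac1K\sum_{j=1}^KE\big|E[W_jF\,|\,\Y]-w_jE[F\,|\,\Y]\big|\to0 .
\end{equation}
Replacing $W$ by $\tilde W$ changes $\eta_K$ by at most $2\|W-\tilde W\|_1$, so we may assume that $W$ is bounded. Put $f_j=W_j-w_j$, $c_j=E[f_jF\,|\,\Y]$ and $\Sigma=(E[f_if_j\,|\,\Y])_{i,j\le K}$. With $|\Sigma|$ the Frobenius norm, the conditional Cauchy--Schwarz inequality gives
\[
|c|^2=E\Big[F\sum_jc_jf_j\,\Big|\,\Y\Big]\le(c'\Sigma c)^{1/2}\le|c|\,|\Sigma|^{1/2}.
\]
Hence $K^{-1}\sum_j|c_j|\le(|\Sigma|/K)^{1/2}$. By (\ref{rwm}),
\[
E|\Sigma|^2=E\Big(\sum_{j\le K}f_j(X)f_j(X')\Big)^2=o(K^2),
\]
and (\ref{eta}) follows.

\emph{Step 4: proof of (\ref{cmix}).}
Take $q=q_0$ and $W=1_{A\cap\tau^{-q}B}/\rho$. Under the measure $W\cdot P$, the triple of Step 1 has the law $1_{A\times B}\cdot Q$. Its mass is $\bar w=P(A)P(B)>0$.

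Let $a\in\X_{\le0}$ and $b\in\X_{>K+q}$ be bounded by one, and let $1\le j\le K$. Under the probability $W_j\cdot P/\bar w$, the variables $X_{\le j}$, $Y_{(j,j+q]}$ and $X_{>j+q}$ are independent. Under this probability, let $a_j$ be the conditional expectation of $a$ given $\Y_{\le j}$, and let $b_j$ be that of $b$ given $\Y_{>j+q}$. Choose versions bounded by one. Then
\[
E[W_jab\,|\,\Y]=w_ja_jb_j,\qquad E[W_ja\,|\,\Y]=w_ja_j,\qquad E[W_jb\,|\,\Y]=w_jb_j .
\]
Apply (\ref{eta}) to $F=ab$, $F=a$ and $F=b$. With $\bar w_K=K^{-1}\sum_{j\le K}w_j$, this gives
\[
E\Big[\bar w_K\,\big|E[ab\,|\,\Y]-E[a\,|\,\Y]E[b\,|\,\Y]\big|\Big]\le3\eta_K .
\]
Since $\bar w_K\to\bar w>0$ in $L^1$, we obtain (\ref{cmix}).

\emph{Step 5: proof of (\ref{cloc}).}
Put $w^\ell_j=E[W_j\,|\,\Y_{(j-\ell,j+\ell]}]$. By (\ref{eta}),
\[
\Big\|\bar w\,E[a\,|\,\Y]-\frac1K\sum_{j=1}^Kw^\ell_ja_j\Big\|_1\le\|\bar w_K-\bar w\|_1+\eta_K+\|w_0-w^\ell_0\|_1 .
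\]
The right side does not depend on $a$ and tends to zero as $K,\ell\to\infty$. The average on the left is $\Y_{\le K+\ell}$-measurable. The same argument applies to $b$. A conditional expectation is, up to a factor two, a best approximation in $L^1$. Hence, uniformly in $T$ and $F$,
\begin{equation}\label{oneside}
\big\|E[F\,|\,\Y]-E[F\,|\,\Y_{\le T+r}]\big\|_1+\big\|E[F\,|\,\Y]-E[F\,|\,\Y_{>-r}]\big\|_1\to0\qquad(r\to\infty).
\end{equation}

Put $G=E[F\,|\,\Y_{\le T+r}]$. By (\ref{oneside}), $E[F\,|\,\Y]$ is uniformly close in $L^1$ to $E[G\,|\,\Y_{>-r}]$. Also $E[G\,|\,\Y_{(-r,T+r]}]=E[F\,|\,\Y_{(-r,T+r]}]$. These two conditional expectations of $G$ differ by at most the variation distance between the conditional laws of $Y_{\le-r}$ given $\Y_{>-r}$ and given $\Y_{(-r,T+r]}$.

By [A2], the law of $(Y_{\le0},Y_{>0})$ has a density with respect to the product of some probability measure and the law of $Y_{>0}$. Apply martingale convergence in $L^1$ to this density. It shows that the expected variation distance between the conditional laws of $Y_{\le0}$ given $\Y_{>0}$ and given $\Y_{(0,\ell]}$ tends to zero as $\ell\to\infty$. Shifting by $r$ and taking $\ell=T+2r$ completes the proof.
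\end{proof}

\begin{proof}[Proof of Theorem \ref{lan}]
Fix $u$. Put $\sigma^2=u'Ju$, and $S_I=\sum_{j\in I}u'\xi_j$ for an interval $I$. Burkholder's inequality gives $\|S_I\|_p\lesssim|I|^{1/2}$ for every $p$. By [A3], $S_{(0,T]}/\sqrt T$ differs by $o_P(1)$ from an $\X_{(0,T]}$-measurable variable. Truncating that variable and using the $L^4$ bound and stationarity, we get
\begin{equation}\label{scoreloc}
\big\|S_I-E[S_I\,|\,\X_I]\big\|_2=o(|I|^{1/2})\qquad(|I|\to\infty).
\end{equation}

\emph{Step 1: blocks.}
Fix $k$, and put $n=\lfloor T/k\rfloor$ and $r=\lfloor\sqrt T\rfloor$. For $1\le i\le k$, define
\[
I_i=\big((i-1)n+2r,\ in-2r\big],\qquad I_i^+=\big((i-1)n+r,\ in-r\big],
\]
\[
x_i=T^{-1/2}E[S_{I_i}\,|\,\X_{I_i}],\qquad\delta_i=\max\big(-1,\min(1,x_i)\big).
\]
Below, $o(1)$ refers to $T\to\infty$ with $k$ fixed. The sign $\approx$ means that the difference vanishes when first $T\to\infty$ and then $k\to\infty$.

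We have $E[x_i]=0$ and $\|x_i\|_p\lesssim k^{-1/2}$. By (\ref{scoreloc}), $E[x_i^2]=\sigma^2/k+o(1)$ and $\sum_ix_i-S_{(0,T]}/\sqrt T\to0$ in $L^2$. Since $|x_i-\delta_i|\le|x_i|^3$ and $|x_i^2-\delta_i^2|\le x_i^4$, it follows that
\begin{equation}\label{delta}
E[\delta_i]=O(k^{-3/2}),\qquad E[\delta_i^2]=\frac{\sigma^2}k+O(k^{-2})+o(1),\qquad\sum_i\delta_i\approx\frac{S_{(0,T]}}{\sqrt T}\ \text{ in }L^2 .
\end{equation}

The density $D$ is an $L^1$-limit of bounded functions of finitely many coordinates. So [A1] gives, for uniformly bounded, possibly complex $F_i\in\X_{I_i^+}$,
\begin{equation}\label{indep}
E_0\Big[\prod_iF_i\Big]=\prod_iE[F_i]+o(1),\qquad E\Big[\prod_iF_i\Big]=\prod_iE[F_i]+o(1).
\end{equation}

\emph{Step 2: the complete likelihood ratio in $L^1$.}
Let $G=\exp(\sum_i\delta_i-\sigma^2/2)$. By [A3] and (\ref{delta}), $G\approx Z^X_T(u)$ in probability. For $c=1,2$, (\ref{delta}) gives
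\[
E[e^{c\delta_i}]=1+\frac{c^2\sigma^2}{2k}+O(k^{-3/2})+o(1).
\]
By (\ref{indep}), $E_0[G]\approx1$ and $\limsup_TE_0[G^2]\lesssim1$. Since $E_0[Z^X_T(u)]=1$,
\begin{equation}\label{L1}
E_0\big|Z^X_T(u)-G\big|=2E_0\big[(G-Z^X_T(u))_+\big]+1-E_0[G]\approx0 .
\end{equation}

\emph{Step 3: factorisation given the record.}
Put
\[
G^\circ=e^{-\sigma^2/2}\prod_{i=1}^kE\big[e^{\delta_i}\,\big|\,\Y_{I_i^+}\big].
\]
For fixed $k$, both $G$ and $G^\circ$ are bounded. Approximate $D$ as in Step 1, apply (\ref{cmix}) $k$ times, and then apply (\ref{cloc}) to each factor. This yields
\[
\big\|E[DG\,|\,\Y]-E[D\,|\,\Y]\,G^\circ\big\|_1=o(1).
\]
As $G^\circ$ is $\Y_{(0,T]}$-measurable, the same holds with $\Y_{(0,T]}$ in place of $\Y$. By Bayes' formula this says that $E_0\big|E_0[G\,|\,\Y_{(0,T]}]-G^\circ\big|=o(1)$. Together with (\ref{L1}),
\begin{equation}\label{factor}
E_0\big|Z_T(u)-G^\circ\big|\approx0 .
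\end{equation}

\emph{Step 4: expansion of the factors.}
Let $t_i$ and $v_i$ be the conditional mean and variance of $\delta_i$ given $\Y_{I_i^+}$. Since $|\delta_i|\le1$,
\[
\big|\log E[e^{\delta_i}\,|\,\Y_{I_i^+}]-t_i-\tfrac12v_i\big|\lesssim E\big[|\delta_i|^3\,\big|\,\Y_{I_i^+}\big].
\]
The sum of the right sides has expectation $O(k^{-1/2})$.

By (\ref{cloc}), $E[\delta_i\,|\,\Y_{(0,T]}]-t_i\to0$ in $L^1$, and hence in $L^2$. So (\ref{delta}) gives $\sum_it_i\approx u's_T$ in $L^2$. By (\ref{indep}) and $E[t_i]=O(k^{-3/2})$, it follows that $\sum_iE[t_i^2]\approx u'\Gamma_Tu$.

Next, $E[v_i^2]\le E[\delta_i^4]\lesssim k^{-2}$, and distinct $v_i$ have covariance $o(1)$. Hence, in $L^2$,
\[
\sum_iv_i\approx\sum_i\big(E[\delta_i^2]-E[t_i^2]\big)\approx\sigma^2-u'\Gamma_Tu .
\]
Thus $\log G^\circ\approx u's_T-\frac12u'\Gamma_Tu$ in probability. The right side is tight and does not involve $k$. So (\ref{factor}) proves
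\[
\log Z_T(u)=u's_T-\tfrac12u'\Gamma_Tu+o_P(1).
\]

Finally, $E[e^{\mathrm it_j}]=1-\frac12E[t_j^2]+O(k^{-3/2})$ and $E[t_j^2]\lesssim1/k$. By (\ref{indep}), the characteristic function of $s_T$ at $u$ equals $\exp(-\frac12u'\Gamma_Tu)+o(1)$ under both $P_0$ and $P$. Jensen's inequality gives $\Gamma_T\le J$. It remains to prove that $\Gamma_T$ converges.

\emph{Step 5: convergence of the information.}
Put $\zeta_I=E[S_I\,|\,\Y_I]$ and $V(n)=\|\zeta_{(0,n]}\|_2^2=n\,u'\Gamma_nu$. For every $W\in L^2(\Y_{(0,n]})$,
\begin{equation}\label{var}
V(n)\ge2E[S_{(0,n]}W]-E[W^2].
\end{equation}
Each $\xi_j$ is orthogonal to $\X_{<j}$. Taking $W=\zeta_{(0,n-1]}$ therefore shows that $V$ is nondecreasing.

Now use (\ref{var}) on $(0,n+r+m]$, with $W=\zeta+\zeta'$, where $\zeta=\zeta_{(0,n]}$ and $\zeta'=\zeta_{(n+r,n+r+m]}$. We have
\[
E[S_{(0,n+r+m]}\zeta]=V(n),\qquad E[S_{(0,n+r+m]}\zeta']=V(m)+E[S_{(0,n]}\zeta']+E[S_{(n,n+r]}\zeta'].
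\]
The last term is $O(\sqrt{rm})$. Davydov's covariance inequality \cite[Section 1.2]{Dou} and the $L^4$ bounds show that $E[S_{(0,n]}\zeta']$ and $E[\zeta\zeta']$ are $O(\alpha(r)^{1/2}\sqrt{nm})$. Hence
\begin{equation}\label{super}
V(n+r+m)\ge V(n)+V(m)-C\big(\alpha(r)^{1/2}\sqrt{nm}+\sqrt{rm}\big).
\end{equation}

Let $n^*=\max(0,\lfloor n-3\sqrt n\rfloor)$ and $\tilde V(n)=V(n^*)$. If $n/2\le m\le2n$, then $\sqrt n+\sqrt m\ge\frac43\sqrt{n+m}$. For large $n$ and $r=\lfloor\sqrt{n+m}\rfloor$ this gives $n^*+r+m^*\le(n+m)^*$. By (\ref{super}), [A1] and monotonicity, there is $\gamma\in(0,1)$ with
\[
\tilde V(n+m)\ge\tilde V(n)+\tilde V(m)-C(n+m)^{1-\gamma}\qquad(n/2\le m\le2n).
\]
By a theorem of de Bruijn and Erd\H os \cite[Theorem 23]{dBE}, this inequality and $\tilde V(n)=O(n)$ imply that $\tilde V(n)/n$ converges. Since $n^*\sim n$ and $n^*$ takes all large integer values, $V(n)/n$ converges. As $u$ is arbitrary, $\Gamma_T$ converges.
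\end{proof}

\subsection{Proofs of Subsection 2.2}

\begin{proof}[Proof of Theorem \ref{mle}]
The argument follows \cite[Chapter I]{IH}, in the polynomial form of \cite{Yos}. We work under $P_0$.

The variable $Z_T(u)^{1/m}$ is the conditional $L^m$ norm of $Z^X_T(u)^{1/m}$ given $\Y_{(0,T]}$. By Minkowski's inequality, $Z_T$ therefore inherits the bound in [B1]. Extend $Z_T^{1/m}$ to $\R^d$ by composing it with the projection onto the convex set $\mathbb U_T$, and call the result $\zeta_T$. Fix $0<\gamma<1-d/m$. By the Kolmogorov--Chentsov theorem, $\zeta_T$ has a continuous version whose $\gamma$-H\"older seminorm on a unit cube is bounded in $L^m$, uniformly in $T$ and in the cube.

Let $\theta=\theta_0+u/\sqrt T$ and $\Psi=\{|M_T-M(\theta_0)|\ge c|\theta-\theta_0|/2\}$. The Cauchy--Schwarz inequality and [B2] give, for every $R_1>0$ and all large $T$,
\begin{equation}\label{aff}
E_0\big[Z_T(u)^{1/2}\big]\le P_0(\Psi)^{1/2}+P_\theta(\Psi^c)^{1/2}\le C_{R_1}|u|^{-R_1}.
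\end{equation}
By Theorem \ref{lan} and uniform integrability, the left side tends to $\exp(-u'\Gamma u/8)$. Letting $|u|\to\infty$ shows that $\Gamma$ is positive definite.

Fix $K>0$. Consider a unit cube that meets $\mathbb U_T$ and lies at a large distance $\varrho$ from the origin. Place in it a grid of mesh $\varrho^{-R_2}$. The H\"older bound and (\ref{aff}) give
\[
P_0\Big(\sup_{\text{cube}}\zeta_T>2\varrho^{-K}\Big)\lesssim\varrho^{\,m(K-\gamma R_2)}+\varrho^{\,dR_2+Km/2-R_1}.
\]
Choose $R_2$ large, then $R_1$ large, and sum over the cubes. Since $K$ is arbitrary, we obtain for every $K$, all $R\ge1$ and all large $T$,
\begin{equation}\label{pld}
P_0\Big(\sup_{u\in\mathbb U_T,\ |u|\ge R}Z_T(u)\ge R^{-K}\Big)\le C_KR^{-K}.
\end{equation}
As $Z_T(\hat u_T)\ge1$, all moments of $\hat u_T$ are bounded.

The H\"older bound also makes the convergence in Theorem \ref{lan} locally uniform: for every $R$,
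\begin{equation}\label{unif}
\sup_{|u|\le R}\big|\log Z_T(u)-u's_T+\tfrac12u'\Gamma u\big|=o_P(1).
\end{equation}
The quadratic function here is strictly concave, with maximiser $\Gamma^{-1}s_T$ and maximum $\frac12s_T'\Gamma^{-1}s_T$. Since $\hat u_T$ is tight, (i) and (ii) follow.

For (iii), apply (\ref{pld}) at the radii $2^jR$, $j\ge0$, with $K>p+d$. Outside an event of probability $O(R^{-K})$,
\[
\int_{\mathbb U_T\cap\{|u|\ge R\}}(1+|u|^p)Z_T(u)\,du\lesssim R^{p+d-K}.
\]
On $\{|u|\le R\}$, use (\ref{unif}) and the continuity of the prior. Letting $T\to\infty$ and then $R\to\infty$, and normalising, proves (iii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{ident}]
Let $g$ be bounded. By [B1], the $P_\theta$-mean of the empirical average of $g$ is continuous in $\theta$. By (\ref{adm}) it converges uniformly to $m_g$, so $m_g$ is continuous.

The statistic in [C2] gives the required lower bound in a neighbourhood of $\theta_0$. For each $\theta$ outside this neighbourhood, [C1] provides a bounded $g$ with $m_g(\theta)\ne m_g(\theta_0)$. By continuity and compactness, finitely many such $g$ separate all these $\theta$ from $\theta_0$ by a fixed amount. Let $M_T$ be the vector of the empirical averages of all the chosen statistics, and let $M$ be the vector of their means $m_g$.
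\end{proof}

\subsection{Proofs of Section 3}

We use the cluster representation \cite{HO}. Immigrants arrive as Poisson processes with rates $\mu^i$, and each founds an independent branching cluster. The law $\bar P_\theta$ is that of the union of all clusters. The law $P_\theta$ is that of the union of the clusters born after time $0$.

By continuity and compactness, every mean offspring matrix of the model is dominated by one of finitely many subcritical matrices. Hence the cluster size has all moments bounded uniformly in $\theta$. The $p$-th cumulant of $N((k-1,k])$ is at most a constant times the $p$-th moment of the cluster size. So these counts are uniformly bounded in every $L^p$. As $e$ is monotone and integrable, the same holds for $\sup_{k-1<t\le k}\Xi_t$, where
\[
\Xi_t=1+\int_{(-\infty,t)}e(t-s)\,N(ds).
\]

In generation $j$ of a cluster, the expected sum of the $(1+\kappa)$-th powers of the delays from the immigrant is $O(j^{1+\kappa}c^j)$ for some $c<1$. A cluster therefore has on average $O((1+t)^{-1-\kappa})$ points with delay above $t$. Let $N^{\rm old}$ be the union of the clusters born before time $0$. Integrating over the birth time gives
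\begin{equation}\label{old}
\bar E_\theta\big[N^{\rm old}((r,\infty))\big]\lesssim(1+r)^{-\kappa}\qquad(r\ge0).
\end{equation}
Finally, put $R_t=\int_{(-\infty,0]}e(t-s)\,N(ds)$. Then $\|R_t\|_2\lesssim\sum_{l\ge0}e(t+l)$, so
\begin{equation}\label{R}
\int_0^\infty\|R_t\|_2\,dt<\infty .
\end{equation}

\subsubsection{Proof of Proposition \ref{hmix} (conditions [A1] and [A2])}

The clusters born after $0$ are independent of $\X_{\le0}$. They determine $N$ on $(r,\infty)$ unless $N^{\rm old}$ has a point there. Thus (\ref{old}) gives [A1].

Given $\X_{\le0}$, the process on $(0,\infty)$ has under $P$ the intensity $\lambda^i_t(\theta_0)+f^i_t$, where $f^i$ is determined by the past and $0\le f^i_t\le R_t$. For almost every past, $f^i$ is bounded, and it is integrable by (\ref{R}). Fix such a past. The density of the conditional law with respect to $P_0$ up to time $T$ is
\[
\exp\sum_i\Big(\int_{(0,T]}\log\Big(1+\frac{f^i_t}{\lambda^i_t(\theta_0)}\Big)dN^i_t-\int_0^Tf^i_t\,dt\Big).
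\]
The first integral increases with $T$. Under either law, its expectation is at most
\[
\int_0^\infty\Big(f^i_t+\frac{(f^i_t)^2}{\mu^i(\theta_0)}\Big)dt<\infty .
\]
So the density converges to a finite positive limit almost surely under both laws, and the two laws are equivalent on $\X_{>0}$.

It follows that $P$ is equivalent to $P|_{\X_{\le0}}\otimes P_0|_{\X_{>0}}$. In particular, $P$ and $P_0$ are equivalent on $\X_{>0}$. Apply the product statement first at time $q$ and then at time $0$. This shows that the law of $(X_{\le0},X_{(0,q]},X_{>q})$ is equivalent to a product measure. That property is preserved when $\Phi$ is applied to the middle block. A law equivalent to a product measure is equivalent to the product of its own marginals. This proves [A2]. \qed

\subsubsection{Proof of Proposition \ref{hlik} (conditions [A3] and [B1], admissibility)}

\emph{Condition} [A3]. Define $\bar\lambda$ and $\bar l_T$ like $\lambda$ and $l_T$, but with the intensity computed from the whole past $(-\infty,t)$. The two intensities, and their first two $\theta$-derivatives, are $O(\Xi_t)$ and differ by at most $R_t$. Both intensities are bounded below by a positive constant. Hence the first two derivatives of $l_T-\bar l_T$ are bounded, uniformly in $\theta$ and $T$, by
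\[
C\int_0^\infty R_t\,\Xi_t^2\,\big(N(dt)+dt\big).
\]
This has finite expectation by (\ref{R}).

We have $\partial_\theta\bar l_T(\theta_0)=\xi_1+\dots+\xi_T$, where
\[
\xi_k=\sum_i\int_{(k-1,k]}\partial_\theta\log\bar\lambda^i_t(\theta_0)\,\big(dN^i_t-\bar\lambda^i_t(\theta_0)\,dt\big).
\]
These are stationary martingale differences with all moments finite. The Hessian of $\bar l_T$ is a sum of $T$ stationary terms, which are continuous in $\theta$ and dominated by integrable variables. At $\theta_0$ each term has mean
\[
-\sum_iE\big[(\partial_\theta\bar\lambda^i_0)(\partial_\theta\bar\lambda^i_0)'/\bar\lambda^i_0\big]=-E[\xi_0\xi_0'].
\]
Taylor's formula and the ergodic theorem give [A3].

\emph{Condition} [B1]. Under $P_\theta$, the score $\partial_\theta l_T(\theta)$ is a martingale whose unit increments are uniformly bounded in $L^m$. Burkholder's inequality gives $\|\partial_\theta l_T(\theta)\|_{L^m(P_\theta)}\lesssim\sqrt T$. Therefore
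\[
E_0\big|\partial_uZ^X_T(u)^{1/m}\big|^m=m^{-m}\,E_\theta\big|T^{-1/2}\partial_\theta l_T(\theta)\big|^m\lesssim1,\qquad\theta=\theta_0+u/\sqrt T .
\]
Integrating along the segment from $u$ to $v$ proves [B1].

\emph{Admissibility.} Let $F=\sum_{k=0}^{T-L}g\circ\tau^k$. Let $\mathcal C_j$ be the collection of clusters born in $(j-1,j]$, and let $|\mathcal C_j|$ be its total number of points. Under $P_\theta$, $F$ is a function of the independent variables $\mathcal C_1,\dots,\mathcal C_T$. Let $F^{(j)}$ be its value after $\mathcal C_j$ is deleted.

The deletion changes at most $L|\mathcal C_j|$ terms, at positions determined by $\mathcal C_j$. Each change is bounded by a polynomial in $|\mathcal C_j|$ and in the number of other points in the window concerned. The other points are independent of $\mathcal C_j$. Conditioning on $\mathcal C_j$, we get $\|F-F^{(j)}\|_{L^p(P_\theta)}\lesssim1$. The $j$-th increment of the Doob martingale of $F$ has norm at most twice this. Burkholder's inequality gives $\|F-E_\theta F\|_{L^p(P_\theta)}\lesssim\sqrt T$.

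Let $p_k$ be the probability that $N^{\rm old}$ has a point in $(k,k+L]$. The Cauchy--Schwarz inequality gives $|E_\theta[g\circ\tau^k]-m_g(\theta)|\lesssim\sqrt{p_k}$. By (\ref{old}), $\sum_kp_k\lesssim1$, so $\sum_{k\le T}\sqrt{p_k}\lesssim\sqrt T$. This proves (\ref{adm}). \qed

\subsection{Proof of Section 4}

\begin{proof}[Proof of Corollary \ref{expo}]
Rescale time so that the bins have width one. If $p<1$, split the events into detected and missed ones. Condition [H] holds.

Put $\gamma=\beta-\alpha$ and $\Lambda=\mu\beta/\gamma$. The stationary process has mean intensity $\Lambda$ and covariance density $\Lambda\,\frac{\beta^2-\gamma^2}{2\gamma}\,e^{-\gamma|t|}$ for $t\ne0$; see \cite{Hawkes}. Hence $\bar E_\theta[Y_1]=p\Lambda$, and for $k\ge1$
\[
\mathrm{Cov}(Y_1,Y_{1+k})=p^2\Lambda\,\frac{\beta^2-\gamma^2}{2\gamma}\cdot\frac{(e^\gamma-1)(1-e^{-\gamma})}{\gamma^2}\,e^{-\gamma k}.
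\]
The mean gives $\Lambda$. The ratio of the first two autocovariances gives $\gamma$. The first autocovariance then gives $\beta$, and thus $\alpha$ and $\mu$. Every step is smooth. So $\theta$ is a smooth function of $m_g(\theta)$ for the admissible statistic $g=(Y_1,Y_1Y_2,Y_1Y_3)$. This proves [C1] and [C2], and Theorem \ref{main} applies.
\end{proof}

\subsection{Proof of Section 5}

\begin{proof}[Proof of Theorem \ref{hmm}]
Take $X_k=(U_k,Y_k)$ and let $P$ be the stationary law at $\theta_0$. Write $Q=Q_{\theta_0}$ and $\pi=\pi_{\theta_0}$. The density $D=(d\nu/d\pi)(U_1)$ is positive. By [M1], $\sup_{\theta,k}E_\theta[V(U_k)]<\infty$, and $X$ is geometrically strongly mixing under $P$ and under every $P_\theta$, uniformly in $\theta$. In particular [A1] holds.

\emph{Condition} [A2]. The law $\pi$ has a density. The set where this density vanishes is $Q^j(x,\cdot)$-null for $\pi$-almost every $x$. So $\pi(dx)Q^j(x,dx')$ has a density $r_j$ with respect to $\pi\otimes\pi$. By the Markov property, the law of $(X_{\le0},X_{>q})$ has the density $r_{q+1}(U_0,U_{q+1})$ with respect to the product of its marginals. Given these two variables, $Y_{(0,q]}$ has a strictly positive density, because $g_{\theta_0}>0$. It remains to find a fixed rectangle on which $r_j>0$ for all large $j$.

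By \cite[Theorem 5.2.2]{MT}, an irreducible chain has a small set. That is, there are a set $\mathsf C$ with $\pi(\mathsf C)>0$, an integer $l$ and a nonzero measure $\nu'$ with $Q^l(x,\cdot)\ge\nu'$ for $x\in\mathsf C$. Invariance of $\pi$ gives $\nu'\ll\pi$. Choose $v$ with $\pi(V\le v)>0$. By [M1], for all large $j$ and all $x$ with $V(x)\le v$,
\[
Q^j(x,\cdot)\ge\tfrac12\pi(\mathsf C)\,\nu' .
\]
So [A2] holds with $A=\{V(U_0)\le v\}$ and $B=\{(d\nu'/d\pi)(U_1)>0\}$.

\emph{Conditions} [A3] \emph{and} [B1]. By [M2] and Scheff\'e's lemma, $q_\theta(x,\cdot)$ and $g_\theta(x,\cdot)$ are $C^2$ in $\theta$ as maps into $L^1$. We may therefore differentiate their integrals twice. It follows that
\[
\xi_k(\theta)=\partial_\theta\log q_\theta(U_{k-1},U_k)+\partial_\theta\log g_\theta(U_k,Y_k)
\]
are martingale differences under the parameter $\theta$, and that $E[\partial_\theta\xi_0(\theta_0)]=-E[\xi_0(\theta_0)\xi_0(\theta_0)']$. Their moments are uniformly bounded by [M1] and [M2]. The complete score is the sum of the $\xi_k(\theta)$, with the transition term omitted for $k=1$. Conditions [A3] and [B1] now follow as in the proof of Proposition \ref{hlik}.

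\emph{Admissibility.} Rosenthal's inequality for strongly mixing sequences \cite[Section 1.4]{Dou} shows that a centred, geometrically mixing sequence that is bounded in every $L^p$ has partial sums of order $\sqrt T$ in every $L^p$. This applies to $g\circ\tau^k-E_\theta[g\circ\tau^k]$, uniformly in $\theta$. By [M1] and the Cauchy--Schwarz inequality, $|E_\theta[g\circ\tau^k]-m_g(\theta)|\lesssim c^{k/2}$. This gives (\ref{adm}). Theorems \ref{lan} and \ref{mle} and Lemma \ref{ident} complete the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BRR} P. J. Bickel, Y. Ritov and T. Ryd\'en. Asymptotic normality of the maximum-likelihood estimator for general hidden Markov models. \emph{Ann. Statist.} 26 (1998), 1614--1635.
\bibitem{dBE} N. G. de Bruijn and P. Erd\H os. Some linear and some quadratic recursion formulas II. \emph{Indag. Math.} 14 (1952), 152--163.
\bibitem{CKS} F. Chen, T.-K. J. Kwan and T. Stindl. Estimating the Hawkes process from a discretely observed sample path. \emph{J. Comput. Graph. Statist.} (2025).
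\bibitem{CL} F. Cheysson and G. Lang. Spectral estimation of Hawkes processes from count data. \emph{Ann. Statist.} 50 (2022), 1722--1746.
\bibitem{CY} S. Clinet and N. Yoshida. Statistical inference for ergodic point processes and application to limit order book. \emph{Stochastic Process. Appl.} 127 (2017), 1800--1839.
\bibitem{DMOH} R. Douc, \'E. Moulines, J. Olsson and R. van Handel. Consistency of the maximum likelihood estimator for general hidden Markov models. \emph{Ann. Statist.} 39 (2011), 474--513.
\bibitem{DMR} R. Douc, \'E. Moulines and T. Ryd\'en. Asymptotic properties of the maximum likelihood estimator in autoregressive models with Markov regime. \emph{Ann. Statist.} 32 (2004), 2254--2304.
\bibitem{Dou} P. Doukhan. \emph{Mixing: Properties and Examples}. Springer, 1994.
\bibitem{Fur} H. Furstenberg. \emph{Recurrence in Ergodic Theory and Combinatorial Number Theory}. Princeton University Press, 1981.
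\bibitem{Goda} M. Goda. Hawkes process and Edgeworth expansion with application to maximum likelihood estimator. arXiv:2005.13846 (2020).
\bibitem{vH} R. van Handel. The stability of conditional Markov processes and Markov chains in random environments. \emph{Ann. Probab.} 37 (2009), 1876--1925.
\bibitem{Hawkes} A. G. Hawkes. Spectra of some self-exciting and mutually exciting point processes. \emph{Biometrika} 58 (1971), 83--90.
\bibitem{HO} A. G. Hawkes and D. Oakes. A cluster process representation of a self-exciting process. \emph{J. Appl. Probab.} 11 (1974), 493--503.
\bibitem{IH} I. A. Ibragimov and R. Z. Has'minskii. \emph{Statistical Estimation: Asymptotic Theory}. Springer, 1981.
\bibitem{JP} J. L. Jensen and N. V. Petersen. Asymptotic normality of the maximum likelihood estimator in state space models. \emph{Ann. Statist.} 27 (1999), 514--535.
\bibitem{LY} L. Le Cam and G. L. Yang. On the preservation of local asymptotic normality under information loss. \emph{Ann. Statist.} 16 (1988), 483--520.
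\bibitem{MT} S. P. Meyn and R. L. Tweedie. \emph{Markov Chains and Stochastic Stability}. Springer, 1993.
\bibitem{Ogata} Y. Ogata. The asymptotic behaviour of maximum likelihood estimators for stationary point processes. \emph{Ann. Inst. Statist. Math.} 30 (1978), 243--261.
\bibitem{SCAP} L. Shlomovich, E. A. K. Cohen, N. Adams and L. Patel. Parameter estimation of binned Hawkes processes. \emph{J. Comput. Graph. Statist.} 31 (2022), 990--1000.
\bibitem{TvH} X. T. Tong and R. van Handel. Conditional ergodicity in infinite dimension. \emph{Ann. Probab.} 42 (2014), 2243--2313.
\bibitem{Yos} N. Yoshida. Polynomial type large deviation inequalities and quasi-likelihood analysis for stochastic differential equations. \emph{Ann. Inst. Statist. Math.} 63 (2011), 431--479.
\end{thebibliography}

\end{document}
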